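\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sets}{\mathcal{M}}
\newcommand{\cycles}{\mathcal{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{Complex subvarieties and mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Gromov's problem on the growth of the mean dimension of spaces of complex
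subvarieties. In a Hermitian manifold with a cocompact action of an amenable group,
the $n$-dimensional subvarieties having volume at most $d$ in every unit ball form a
system of mean dimension $O(d^{n+1})$. This order is attained in $\CC^N$, and for
divisors in $\CC^N$ we also find the leading coefficient. The main step is a
non-degeneracy theorem: every irreducible component of such a subvariety contains a
smooth graph over a ball of radius $c/\sqrt d$ which avoids the other components.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $W$ be a connected Hermitian manifold of complex dimension $N$. Let $\Gamma$ be a
countable group acting on $W$ by holomorphic isometries, and suppose that some compact
set meets every orbit. The basic example is $W=\CC^N$ with $\Gamma=\ZZ^{2N}$.
Fix $1\le n\le N-1$. A \emph{cycle} is a locally finite sum $Z=\sum m_YY$, possibly
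empty, of distinct irreducible closed $n$-dimensional analytic sets $Y\subset W$ with
positive integer multiplicities. Its support is denoted by $|Z|$, and we set
$\vol(Z\cap A):=\sum m_Y\vol_{2n}(Y\cap A)$.

For a real number $d\ge1$, let $\cycles_d$ be the space of cycles satisfying
\[ \vol(Z\cap B)\le d\quad\text{for every open ball $B\subset W$ of radius one},\]
with the weak topology of currents. Let $\sets_d$ be the space of closed analytic sets
of pure dimension $n$ (including the empty set) satisfying the same condition, with
the topology of local Hausdorff convergence. By Bishop's theorem and its version for
cycles, both spaces are compact and metrizable, and the map $\cycles_d\to\sets_d$,
$Z\mapsto|Z|$, is continuous \cite[Sections 15 and 16]{Chirka}. The group $\Gamma$
acts on them. They are usually infinite dimensional, and for amenable $\Gamma$ their
size is measured by the mean dimension $\dim(\,\cdot:\Gamma)$
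(see Section \ref{subsection: review}).

The study of these systems was started by Gromov \cite[Chapter 4]{Gromov}. He proved an
upper bound on the mean dimension by sampling subvarieties and embedding the system in
a shift \cite[p.~408, Corollary]{Gromov}. His bound is far above the expected value,
and he posed the problem of improving it
\cite[p.~409, Remarks and open questions (a)]{Gromov}. Tsukamoto recalled this as an
open problem in \cite[Section 1.1]{Tsukamoto-YM} and
\cite[Section 1]{Tsukamoto-Brody}. The order suggested by algebraic geometry is
$d^{n+1}$, the order of the number of parameters of a hypersurface of degree $d$ in
$\CC P^{n+1}$. Our main result gives this order in general. No K\"ahler condition is
needed.

\begin{theorem}\label{thm: main}
There is a constant $C=C(W,\Gamma)$ such that, for every $d\ge1$, both $\sets_d$ and
$\cycles_d$ embed equivariantly in a shift $([0,1]^K)^\Gamma$ with $K\le Cd^{n+1}$.
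In particular, if $\Gamma$ is amenable, then
\[ \dim(\sets_d:\Gamma)\le Cd^{n+1},\qquad \dim(\cycles_d:\Gamma)\le Cd^{n+1}.\]
\end{theorem}

\begin{corollary}\label{cor: Barlet}
Let $W$ be a compact Hermitian manifold. At an $n$-cycle of volume at most $d$
$(d\geq 1)$, the Barlet cycle space of $W$ has dimension at most $C(W)d^{n+1}$.
\end{corollary}

Indeed a compact neighborhood of such a cycle in the Barlet space \cite{Barlet} maps
continuously and injectively to $\cycles_{d+1}$, and we apply Theorem \ref{thm: main}
with trivial $\Gamma$. For projective $W$ this order of growth is known; see Lehmann
\cite{Lehmann}.

In Euclidean space the exponent is exact, and for divisors we can find the constant.

\begin{theorem}\label{thm: Euclidean}
Let $W=\CC^N$ and $\Gamma=\ZZ^{2N}$.

\noindent
(i) For large $d$, both $\dim(\sets_d:\Gamma)$ and $\dim(\cycles_d:\Gamma)$ lie between
$C^{-1}d^{n+1}$ and $Cd^{n+1}$, where $C=C(N)$.

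\noindent
(ii) If $n=N-1$, then
\[ \lim_{d\to\infty}\frac{\dim(\cycles_d:\Gamma)}{d^N}
 =\sup_{d\ge1}\frac{\dim(\cycles_d:\Gamma)}{d^N}
 =2\left(\frac{(N-1)!}{\pi^N}\right)^N.\]
\end{theorem}

This follows from Theorem \ref{thm: main} and Propositions \ref{prop: upper} and
\ref{prop: lower} below. We claim no novelty for the order of the lower bound in (i),
which goes back to Gromov's comparison with algebraic varieties. We prove it because
(ii) requires the precise constant. We do not determine the leading coefficient in
higher codimension.

\subsection{Non-degenerate subvarieties}\label{subsection: non-degenerate}
Let $B_r\subset\CC^N$ be the open ball of radius $r$ around the origin. Fix finitely
many holomorphic open embeddings of a neighborhood of $\overline B_{10}$ into $W$,
such that the $\Gamma$-translates of the images of $B_1$ cover $W$. We call them
\emph{basic charts}, and we call their $\Gamma$-translates \emph{charts}. A chart
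$\alpha$ has a coordinate $z_\alpha$, and $B_r^\alpha:=\{|z_\alpha|<r\}\subset W$.
A \emph{coordinate projection} $\pr:\CC^N\to\CC^n$ is a map which keeps $n$ of the $N$
coordinates.

\begin{definition}
Let $Z\subset W$ be an analytic set of pure dimension $n$. A \emph{sheet of radius $r$}
of $Z$ is a relatively open subset $\Sigma\subset Z$ such that, for some chart $\alpha$
and some coordinate projection, $\Sigma$ is contained in $B_3^\alpha$ and is the graph
of a holomorphic map over an open ball of radius $r$ in $\CC^n$. We say that $Z$ is
\emph{$r$-non-degenerate} if every irreducible component of $Z$ contains a sheet of $Z$
of radius $r$.
\end{definition}

Since a sheet is open in $Z$, it contains no singular point of $Z$.

\begin{example}
Let $Z\subset\CC^N$ be the union of the hyperplanes $\{z_j=\lambda\}$ with
$1\le j\le N$ and $\lambda\in\delta\ZZ[i]$, where $\delta$ is small. It belongs to
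$\sets_d$ with $d=O(\delta^{-2})$, and its sheets have radius $O(\delta)$. So the order
of the radius in Theorem \ref{thm: non-degenerate} below is optimal.
\end{example}

Non-degeneracy tells us how densely we have to sample.

\begin{theorem}\label{thm: embedding}
Let $d\geq 1$ and $0<r\le1$. If all members of $\sets_{2d}$ are $r$-non-degenerate, then
$\sets_d$ and $\cycles_d$ embed equivariantly in $([0,1]^K)^\Gamma$ with
$K\le C(W,\Gamma)\,d\,r^{-2n}$.
\end{theorem}

The next theorem, of Bloch type, says that non-degeneracy is automatic.

\begin{theorem}\label{thm: non-degenerate}
There is $c=c(W,\Gamma)\in(0,1]$ such that, for all $d\ge1$, every $Z\in\sets_d$ is
$(c/\sqrt d)$-non-degenerate.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}, assuming Theorems
\ref{thm: embedding} and \ref{thm: non-degenerate}]
Apply Theorem \ref{thm: embedding} with $r=c/\sqrt{2d}$. Then
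$K\le C2^nc^{-2n}d^{n+1}$. A subsystem of $([0,1]^K)^\Gamma$ has mean dimension at most
$K$.
\end{proof}

Our strategy resembles the work of Matsuo and Tsukamoto \cite{MT} on Brody curves.
They single out a non-degeneracy condition, change a Hermitian metric by a bounded
factor to make its curvature positive, solve the $\bar\partial$-equation with uniform
estimates, and use the solutions to deform curves. We take similar steps with a singular
metric attached to $Z$. The factor needed is of size $e^{O(d)}$, and its curvature
$O(d)$ is the source of the scale $1/\sqrt d$. The solutions give vector fields which
move a point inside $Z$ and sweep out a sheet. The lower bound in Theorem
\ref{thm: Euclidean} uses a several-variable sum resembling their infinite gluing of the
rational function $a/z^3$. Borrowed tools are credited where they appear.

\section{Some preliminaries}

\subsection{Review of mean dimension}\label{subsection: review}
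The references are Gromov \cite{Gromov} and Lindenstrauss--Weiss \cite{LW}.
For a compact metric space $(X,\dist)$, let $\mathrm{Widim}_\varepsilon(X,\dist)$ be
the least dimension of a polyhedron to which $X$ maps continuously with fibers of
diameter at most $\varepsilon$. Let $\#(X,\dist,\varepsilon)$ be the least number of
sets of diameter at most $\varepsilon$ covering $X$. Suppose that a countable amenable
group $\Gamma$ acts continuously on $X$, and set
$\dist_\Omega(x,y):=\sup_{\gamma\in\Omega}\dist(\gamma x,\gamma y)$. For a F{\o}lner
sequence $\Omega_L$,
\[ \dim(X:\Gamma):=\lim_{\varepsilon\to0}\lim_{L\to\infty}
 \frac{\mathrm{Widim}_\varepsilon(X,\dist_{\Omega_L})}{|\Omega_L|}.\]
This is a topological invariant. It is monotone under equivariant embeddings, and it
equals $K$ for the shift $([0,1]^K)^\Gamma$. For $\Gamma=\ZZ^{2N}$ and
$\Omega_L=\ZZ^{2N}\cap[0,L)^{2N}$ we will use the Lindenstrauss--Weiss inequality
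(\cite[Theorem 4.2]{LW}, in its standard form for $\ZZ^{2N}$-actions):
\begin{equation}\label{eq: LW}
 \dim(X:\ZZ^{2N})\le\liminf_{\varepsilon\to0}\ \limsup_{L\to\infty}
 \frac{\log\#(X,\dist_{\Omega_L},\varepsilon)}{L^{2N}|\log\varepsilon|}.
\end{equation}

\subsection{Charts and proper projections}\label{subsection: charts}
Up to the end of Section \ref{section: non-degenerate}, the letters $C,C_0,C_1,\dots$
and the constants in $O(\cdot)$ depend only on $W$, $\Gamma$ and the basic charts,
unless we say otherwise. They do not depend on $d$ or $Z$. The value of $C$ may change
from line to line.

All charts are isometric copies of finitely many. Hence the Euclidean and Hermitian
metrics are uniformly equivalent on $\overline B{}^\alpha_{10}$. For $x\in B_6^\alpha$
and $y\in B^\alpha_{10}$, the distance from $x$ to $y$ in $W$ is uniformly comparable
to $|z_\alpha(y)-z_\alpha(x)|$. Moreover
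\begin{equation}\label{eq: volume in chart}
 \vol(Z\cap B^\alpha_{10})\le Cd\qquad(Z\in\cycles_d).
\end{equation}
For each $x\in W$ we can choose a smooth cut-off $\xi_x:W\to[0,1]$ with the following
properties. It equals one on a ball of uniform radius around $x$. Its first two
derivatives are uniformly bounded. Its support lies in $\{|z_\alpha-z_\alpha(x)|<1\}$
for every chart $\alpha$ with $x\in B_6^\alpha$.

We also use the basic facts on proper projections \cite{Chirka}. Let $Z$ be a non-zero
$n$-cycle in an open subset of $\CC^N$, and suppose that $\pr$ maps $|Z|$ properly to a
ball $V'\subset\CC^n$. Then this map is surjective and has finite fibers. Each
$p\in|Z|$ has a local degree, a positive integer which takes the multiplicities of $Z$
into account. The sum $m$ of the local degrees over a fiber does not depend on the
fiber, and $\int_Z\pr^*\omega=m\int_{V'}\omega$ for compactly supported $(n,n)$-forms
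$\omega$. In particular the Euclidean volume of $Z$ is at least $m\,\vol(V')$.

\section{Proof of Theorem \ref{thm: embedding}}

As in Gromov's argument, we sample a subvariety along transversals. We record only the
intersection points around which it projects properly over a ball of definite size.
The number of these points is controlled by the volume.

Set $\delta:=r/(4\sqrt n)$. Every open ball of radius $r$ in $\CC^n$ contains a closed
ball of radius $\delta$ centered at a point of the lattice $3\delta\ZZ[i]^n$. Consider
the triples $(\alpha,\pr,a)$ consisting of a basic chart, a coordinate projection and a
point $a\in3\delta\ZZ[i]^n$ with $|a|<3$. Label them by $j=1,\dots,J$. When we discuss
the $j$-th triple, we identify $B^\alpha_{10}$ with $B_{10}$. Set
\[ E_j:=\{(Z,p)\in\sets_d\times\overline B_4\mid p\in Z,\ \pr(p)=a\}.\]
This is a compact metrizable space. For $(Z,p)\in E_j$, we call $p$ a \emph{$j$-sample}
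of $Z$ if there is an open set $U$ with $p\in U\Subset B_4$ and
\begin{equation}\label{eq: sample}
 Z\cap\partial U\cap\{|\pr-a|\le\delta\}=\emptyset.
\end{equation}
Avoiding a compact set is an open condition on $Z$. So these pairs $(Z,p)$ form an open
subset of $E_j$. Choose a continuous function $w_j:E_j\to[0,1]$ which is positive
exactly on this subset.

By \eqref{eq: sample}, the set $Z\cap U\cap\{|\pr-a|<\delta\}$ projects properly to the
ball of radius $\delta$ around $a$. In particular a $j$-sample is an isolated point of
$Z\cap\pr^{-1}(a)$. For a cycle $Z$, its $j$-samples are those of $|Z|$, and we denote
the local degree of $Z$ at a $j$-sample $p$ by $m_j(Z,p)$.

\begin{lemma}\label{lemma: number of samples}
There is an integer $k\le Cd\,r^{-2n}$ such that $\sum_j\sum_pm_j(Z,p)\le k$ for all
$Z\in\cycles_d$, where $p$ runs over the $j$-samples of $Z$.
\end{lemma}

\begin{proof}
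A finite union of sets $U$ satisfying \eqref{eq: sample} satisfies it again. Hence the
local degrees at any finite collection of $j$-samples add up to at most
\[ C\delta^{-2n}\,\vol\bigl(Z\cap B_4\cap\{|\pr-a|<\delta\}\bigr).\]
For fixed $\alpha$ and $\pr$, the sets $\{|\pr-a|<\delta\}$ are disjoint. Sum over $j$
and use \eqref{eq: volume in chart}.
\end{proof}

Define a finite subset $\Psi(Z)\subset\RR^2\times\CC^N$ and a measure $\mu(Z)$ on
$\{1,\dots,J\}\times\overline B_4$ by
\begin{align*}
 \Psi(Z)&:=\{0\}\cup\{w_j(Z,p)\cdot(1,j,p)\mid 1\le j\le J,\
 \text{$p$ is a $j$-sample}\} &&(Z\in\sets_d),\\
 \mu(Z)&:=\sum_j\sum_pw_j(|Z|,p)\,m_j(Z,p)\,\delta_{(j,p)} &&(Z\in\cycles_d).
\end{align*}
Here $\delta_{(j,p)}$ is the Dirac measure. Each of $\Psi(Z)$ and $\mu(Z)$ determines
the $j$-samples of $Z$ for all $j$.

\begin{lemma}\label{lemma: continuity}
The map $\Psi$ is continuous for the Hausdorff distance, and the map $\mu$ is
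continuous for the weak topology.
\end{lemma}

\begin{proof}
Let $Z_\nu\to Z$ in $\sets_d$ or in $\cycles_d$, and fix $j$. Around each $j$-sample $p$
of $Z$ choose a product of balls $V=V'\times V''\Subset B_4$, with $V'\subset\CC^n$
centered at $a$, such that
\[ |Z|\cap\overline V\cap\pr^{-1}(a)=\{p\},\qquad
 |Z|\cap(\overline{V'}\times\partial V'')=\emptyset.\]
We take these finitely many sets $V$ to be disjoint. For large $\nu$, the set $|Z_\nu|$
meets $V$ and avoids a fixed neighborhood of $\overline{V'}\times\partial V''$. Hence
$|Z_\nu|\cap V$ projects properly onto $V'$, and $|Z_\nu|\cap V\cap\pr^{-1}(a)$ is not
empty. All points of this set tend to $p$, and their weights $w_j$ tend to
$w_j(|Z|,p)>0$. On the other hand, by the compactness of $E_j$, the weights of the
$j$-samples of $Z_\nu$ lying outside all the sets $V$ tend uniformly to zero. This
proves the continuity of $\Psi$.

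In the case of cycles, take a compactly supported $(n,n)$-form $\omega$ on $V'$ of
integral one. The local degrees of $Z_\nu$ on $V\cap\pr^{-1}(a)$ add up to
$\int_{Z_\nu\cap V}\pr^*\omega$, which tends to $\int_{Z\cap V}\pr^*\omega=m_j(Z,p)$.
The local degrees at the remaining samples add up to at most $k$. Hence
$\mu(Z_\nu)\to\mu(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: embedding}]
The map $\Psi$ takes values in the space of non-empty subsets of a fixed cube in
$\RR^{2N+2}$ with at most $k+1$ points. This compact metric space is a countable union
of compact sets, each homeomorphic to a product of at most $k+1$ disjoint closed boxes.
By the countable sum theorem its dimension is at most $D:=(2N+2)(k+1)$. In the same
way, the positive measures on $\{1,\dots,J\}\times\overline B_4$ of mass at most $k$,
supported on at most $k$ points, form a compact metrizable space of dimension at most
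$(2N+1)k\le D$. By the Menger--N\"obeling theorem both spaces embed in $[0,1]^K$ with
$K=2D+1$. (See \cite{HW} for these two theorems.) So it is enough to prove that the
continuous equivariant maps
\[ Z\mapsto(\Psi(\gamma Z))_{\gamma\in\Gamma},\qquad
 Z\mapsto(\mu(\gamma Z))_{\gamma\in\Gamma}\]
are injective.

First note that a sheet $\Sigma$ of $Z\in\sets_d$ of radius $r$ in a basic chart
contains a sample of $Z$, for the same chart and projection. Indeed $\pr(\Sigma)$
contains a closed ball of radius $\delta$ around a lattice point $a$ with $|a|<3$. The
set $P:=\Sigma\cap\{|\pr-a|\le\delta\}$ is compact. Since $\Sigma$ is open in $Z$,
there is an open set $U\Subset B_4$ with $P\subset U$ and
$Z\cap\overline U\subset\Sigma$. This $U$ satisfies \eqref{eq: sample}.

Let $Z,Z'\in\sets_d$, and suppose that $\gamma Z$ and $\gamma Z'$ have the same
$j$-samples for all $j$ and $\gamma$. Suppose that an irreducible component $Y$ of $Z$
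is not contained in $Z'$. Since $Z\cup Z'\in\sets_{2d}$, there is a sheet
$\Sigma\subset Y$ of $Z\cup Z'$ of radius $r$. We claim $\Sigma\cap Z'=\emptyset$.
Otherwise, near a common point, $Z'$ would be an $n$-dimensional analytic subset of the
$n$-dimensional manifold $\Sigma$. It would then contain an open piece of $Y$, and
hence all of $Y$. After a translation by an element of $\Gamma$, the sheet $\Sigma$
lies in a basic chart. It is also a sheet of $Z$. So it contains a sample of $Z$ which
does not belong to $Z'$. This is a contradiction. Thus $Z\subset Z'$, and $Z=Z'$ by
symmetry.

Finally let $Z,Z'\in\cycles_d$ satisfy $\mu(\gamma Z)=\mu(\gamma Z')$ for all $\gamma$.
We have just seen that $|Z|=|Z'|$. After a translation, any given component $Y$ has a
$j$-sample $p$ on a sheet of $|Z|$, with $m_j(Z,p)=m_Y$. The weight $w_j(|Z|,p)$ is
positive and depends only on the support. So $Y$ has the same multiplicity in $Z$ and
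in $Z'$.
\end{proof}

\section{Proof of Theorem \ref{thm: non-degenerate}}\label{section: non-degenerate}

Throughout this section we fix $Z\in\sets_d$ and set $q:=N-n$. We denote the regular
part of $Z$ by $Z_{\mathrm{reg}}$, and we use $\ddc=(i/\pi)\partial\bar\partial$.

\subsection{A singular metric and its perturbation}
Fix a smooth function $\chi:\CC^N\to[0,1]$ supported in $B_9$ and equal to one on $B_8$.
In the coordinate of a chart $\alpha$, define
\[ u_\alpha(x):=\int_{y\in Z}\chi(y)\log|y-x|\,\bigl(\ddc_y\log|y-x|\bigr)^n
 \qquad(x\in B_6^\alpha\setminus Z).\]
This is a potential of Lelong--Skoda type. Skoda \cite{Skoda} used such potentials and
$L^2$-estimates to find equations of analytic sets in $\CC^N$. Vigny \cite{Vigny}
developed a version on compact K\"ahler manifolds. We regard $e^{-2qu_\alpha}$ as a
singular Hermitian metric on the trivial line bundle. The next lemma shows that a
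factor $e^{O(d)}$ makes its curvature non-negative, and that up to such a factor it
does not depend on the chart.

\begin{lemma}\label{lemma: potential}
There is a constant $C_0$ with the following properties.

\noindent
(i) $u_\alpha\le C_0d$, and $u_\alpha+C_0d\,|z_\alpha|^2$ extends to a plurisubharmonic
function on $B_6^\alpha$.

\noindent
(ii) $|u_\alpha-u_\beta|\le C_0d$ on $(B_6^\alpha\cap B_6^\beta)\setminus Z$.

\noindent
(iii) Every point of $Z_{\mathrm{reg}}\cap B_6^\alpha$ has a neighborhood on which
$u_\alpha-\log\dist(\cdot,Z)$ is bounded. (No uniformity is claimed here.)
\end{lemma}

\begin{proof}
Since $x\notin Z$, all the integrands below are smooth near $Z$. We can integrate by
parts because the current of integration over $Z$ is closed.

(i) Set $\varphi(x,y):=\log|y-x|$. The derivatives of $\chi$ are supported in
$\{8\le|y|\le9\}$, where $\varphi$ and its first two derivatives are bounded. By
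\eqref{eq: volume in chart},
\[ \int_Z\chi\,(\ddc_y\varphi)^n
 =\int_Z\varphi\,\ddc\chi\wedge(\ddc_y\varphi)^{n-1}=O(d).\]
Since $\varphi\le\log15$ on the support of $\chi$, we get $u_\alpha\le Cd$.

Now let $\ddc$ act on both variables. The function $u_\alpha$ is the fiber integral of
$\chi\varphi(\ddc\varphi)^n$ over $y\in Z$, and fiber integration commutes with $\ddc$.
So on $B_6\setminus Z$
\[ \ddc u_\alpha=\int_{y\in Z}\chi\,(\ddc\varphi)^{n+1}
 +\int_{y\in Z}\bigl(\ddc(\chi\varphi)-\chi\,\ddc\varphi\bigr)\wedge(\ddc\varphi)^n.\]
The first term is a non-negative $(1,1)$-form, because $\varphi$ is plurisubharmonic in
$(x,y)$. The integrand of the second term is supported in $\{8\le|y|\le9\}$, so this
term is $O(d)$. Thus $u_\alpha+Cd\,|z|^2$ is plurisubharmonic outside $Z$. It is
bounded above, and hence extends across $Z$.

(ii) Fix $x$. Set $\xi:=\xi_x$, $\varphi:=\log|z_\alpha-z_\alpha(x)|$ and
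$\varphi':=\log|z_\beta-z_\beta(x)|$. Outside a ball of uniform radius around $x$, the
integrands defining $u_\alpha(x)$ and $u_\beta(x)$ are uniformly bounded. Hence
\[ u_\alpha(x)-u_\beta(x)
 =\int_Z\xi\,\bigl(\varphi(\ddc\varphi)^n-\varphi'(\ddc\varphi')^n\bigr)+O(d).\]
Moving one $\ddc$ onto $\xi$ as in (i), we also have
\begin{equation}\label{eq: mixed mass}
 0\le\int_Z\xi\,(\ddc\varphi)^l\wedge(\ddc\varphi')^{n-l}\le Cd\qquad(0\le l\le n),
\end{equation}
and these integrands are non-negative on $Z$. Set $g:=\varphi-\varphi'$ and
$\Theta:=\sum_{l=0}^{n-1}(\ddc\varphi)^l\wedge(\ddc\varphi')^{n-1-l}$. By Section
\ref{subsection: charts}, $|g|\le C$ on the support of $\xi$. We have
\[ \varphi(\ddc\varphi)^n-\varphi'(\ddc\varphi')^n
 =g\,(\ddc\varphi)^n+\varphi'\,\ddc g\wedge\Theta,\]
\[ \int_Z\xi\varphi'\,\ddc g\wedge\Theta=\int_Zg\,\ddc(\xi\varphi')\wedge\Theta
 =\int_Zg\,\xi\,\ddc\varphi'\wedge\Theta+O(d).\]
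Now (ii) follows from $|g|\le C$ and \eqref{eq: mixed mass}.

(iii) Here the constants may depend on $Z$ and on the point. Choose holomorphic
coordinates $(y',y'')\in\CC^n\times\CC^q$ around the point in which $Z=\{y''=0\}$. The
proof of (ii) applies equally to this coordinate system. Let $x=(x',x'')$ be near the
point, and set $s:=|x''|$. Substituting $y'=x'+sw$, we find for a small fixed $r_1>0$
\[ u_\alpha(x)=\int_{|w|<r_1/s}\Bigl(\log s+\tfrac12\log(1+|w|^2)\Bigr)
 \frac{n!\,\dd\vol(w)}{\pi^n(1+|w|^2)^{n+1}}+O(1).\]
The measure here has total mass one on $\CC^n$, and mass $O(s^2)$ on $\{|w|\ge r_1/s\}$.
The function $\log(1+|w|^2)$ is integrable against it. Thus $u_\alpha(x)=\log s+O(1)$.
\end{proof}

\subsection{$L^2$-estimate}
Let $H_\alpha$ be the space of holomorphic functions $G$ on $B_5^\alpha$ with
\[ \norm G_\alpha^2:=\int_{B_5^\alpha}|G|^2e^{-2qu_\alpha}<\infty,\]
where we use the Lebesgue measure of the chart. The function $\dist(\cdot,Z)^{-2q}$ is
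not integrable near any point of $Z_{\mathrm{reg}}$. So by Lemma \ref{lemma: potential}
(iii), every $G\in H_\alpha$ vanishes on $Z\cap B_5^\alpha$. For
$x\in Z_{\mathrm{reg}}\cap B_4^\alpha$ set
\[ J_\alpha(x):=\sup\bigl\{|\dd G_1\wedge\dots\wedge\dd G_q|(x)\bigm|
 G_l\in H_\alpha,\ \norm{G_l}_\alpha\le1\bigr\},\]
where we use the Euclidean norm of the chart.

\begin{lemma}\label{lemma: Jacobian}
There is a constant $C_1$ such that
\[ 0<J_\alpha(x)\le e^{C_1d},\qquad J_\beta(x)\ge e^{-C_1d}J_\alpha(x)\]
for all charts $\alpha,\beta$ and all
$x\in Z_{\mathrm{reg}}\cap B_4^\alpha\cap B_4^\beta$.
\end{lemma}

\begin{proof}
The upper bound follows from $u_\alpha\le C_0d$ and the Cauchy estimates.

We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hormander} in the following form.
If $\phi$ is plurisubharmonic on $B_5$ and $f$ is a $\bar\partial$-closed $(0,1)$-form
with $\int|f|^2e^{-\phi}<\infty$, then $\bar\partial v=f$ has a solution with
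$\int|v|^2e^{-\phi}\le C\int|f|^2e^{-\phi}$, where $C$ does not depend on $\phi$.
We apply it on $B_5^\beta$ with the plurisubharmonic weight
\[ \phi:=2q\bigl(u_\beta+C_0d\,|z_\beta|^2\bigr)+2(N+1)\log|z_\beta-z_\beta(x)|.\]
Let $G\in H_\alpha$, and solve $\bar\partial v=G\,\bar\partial\xi_x$. The support of
$\bar\partial\xi_x$ lies in $B^\alpha_5\cap B^\beta_5$ and keeps a uniform distance from
$x$. So Lemma \ref{lemma: potential} (ii) gives
\[ \int|v|^2e^{-2qu_\beta}\le e^{Cd}\int|v|^2e^{-\phi}\le e^{Cd}\norm G_\alpha^2.\]
The function $v$ is holomorphic near $x$. Since $u_\beta$ is bounded above,
$|v|^2|z_\beta-z_\beta(x)|^{-2N-2}$ is integrable. Hence $v(x)=0$ and $\dd v(x)=0$.
Therefore $G':=\xi_xG-v$ belongs to $H_\beta$ and satisfies
\[ \dd G'(x)=\dd G(x),\qquad\norm{G'}_\beta\le e^{Cd}\norm G_\alpha.\]
This proves the comparison of $J_\alpha$ and $J_\beta$.

For the positivity, take $q$ local defining functions of $Z$ at $x$ with independent
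differentials. They are $O(\dist(\cdot,Z))$, so by Lemma \ref{lemma: potential} (iii)
they are square integrable against $e^{-2qu_\alpha}$ near $x$. Repeat the above
construction with $\beta=\alpha$ and a cut-off of sufficiently small support. We obtain
$q$ elements of $H_\alpha$ with independent differentials at $x$.
\end{proof}

\subsection{Deformation of a point}
We first find, on each component, a place where the Jacobian of some equations is
almost maximal. Working at such a place is the idea of the Bloch--Brody argument
\cite{Brody}. The quadratic penalty which keeps it away from the edge of a chart is the
patching device used in Demailly's regularization of currents \cite{Demailly}.

\begin{proposition}\label{prop: good point}
Let $Y$ be an irreducible component of $Z$. There are a chart $\alpha$, a point
$x_0\in Y\cap Z_{\mathrm{reg}}\cap B_2^\alpha$, and holomorphic functions
$G_1,\dots,G_q$ on $B_5^\alpha$ vanishing on $Z$, such that
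$\Omega:=\dd G_1\wedge\dots\wedge\dd G_q$ satisfies
\[ |\Omega|(x_0)=1,\qquad
 |\Omega|\le C\ \text{ on }\ Y\cap\{|z_\alpha-z_\alpha(x_0)|<1/\sqrt d\}.\]
\end{proposition}

\begin{proof}
Set $A:=C_1+1$. Let $M$ be the supremum of
\[ J_\alpha(x)\exp\bigl(-Ad\,|z_\alpha(x)|^2\bigr)\]
over all charts $\alpha$ and all $x\in Y\cap Z_{\mathrm{reg}}\cap B_4^\alpha$. By Lemma
\ref{lemma: Jacobian}, $0<M<\infty$. Choose $(\alpha,x_0)$ at which the value exceeds
$M/2$. There is a chart $\beta$ with $x_0\in B_1^\beta$. If $|z_\alpha(x_0)|\ge2$, then
the value at $(\beta,x_0)$ would exceed $e^{(3A-C_1)d}M/2>M$. Hence $x_0\in B_2^\alpha$.

Work in the chart $\alpha$. Choose $G_l\in H_\alpha$ of norm at most one with
$|\Omega|(x_0)e^{-Ad|x_0|^2}>M/2$. For $z\in Y\cap Z_{\mathrm{reg}}\cap B_4$, and by
continuity for all $z\in Y\cap B_4$,
\[ |\Omega|(z)\le Me^{Ad|z|^2}\le2|\Omega|(x_0)
 \exp\bigl(2Ad\,\mathrm{Re}\langle z-x_0,x_0\rangle+Ad\,|z-x_0|^2\bigr).\]
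Multiply $G_1$ by the holomorphic function
$\exp(-2Ad\langle z-x_0,x_0\rangle)/|\Omega|(x_0)$. Since $G_1=0$ on $Y$, this
multiplies $\Omega$ by the same function at the points of $Y$. The new form satisfies
$|\Omega|(x_0)=1$, and $|\Omega|(z)\le2e^A$ for $z\in Y$ with $|z-x_0|<1/\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: non-degenerate}]
Let $Y$ be an irreducible component of $Z$, and take the data of Proposition
\ref{prop: good point}. Set $\rho:=1/\sqrt d$ and $G:=(G_1,\dots,G_q)$. The ball
$B(x_0,\rho)$ is contained in $B_3$. The coefficients of $\Omega$ are the $q\times q$
minors of the Jacobian matrix of $G$. So we can split the coordinates as
$z=(z',z'')\in\CC^n\times\CC^q$ in such a way that $b:=\det(\partial G/\partial z'')$
satisfies $|b(x_0)|\ge1/C$. Set $\pr(z):=z'$. For $t\in\CC^n$ define a holomorphic
vector field on $B_5$ by
\[ X_t:=\Bigl(b\,t,\ -\mathrm{adj}\Bigl(\frac{\partial G}{\partial z''}\Bigr)
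 \frac{\partial G}{\partial z'}\,t\Bigr),\]
where $\mathrm{adj}$ is the adjugate matrix. We have $\dd G(X_t)=0$. By Cramer's rule,
the coefficients of $X_t$ as a linear function of $t$ are zero or, up to sign,
coefficients of $\Omega$. Hence
\begin{equation}\label{eq: speed}
 |X_t|\le C_2|t|\quad\text{on }Y\cap B(x_0,\rho).
\end{equation}

Let $\gamma(s)$, $s\ge0$, be the maximal solution of $\gamma'=X_t(\gamma)$ in $B_5$ with
$\gamma(0)=x_0$. Near $x_0$ we have $Y=\{G=0\}$, so $\gamma(s)\in Y$ for small $s$. The
curve $\gamma$ is real analytic and $Y$ is a closed analytic set. Hence $\gamma$ stays
in $Y$ for its whole lifetime. Set $\tau:=\rho/(2C_2)$. By \eqref{eq: speed}, if
$|t|<\tau$ then $\gamma$ exists up to time one and $|\gamma(1)-x_0|\le\rho/2$. Thus
$\Phi(t):=\gamma(1)$ defines a holomorphic map
\[ \Phi:\{|t|<\tau\}\to Y\cap B(x_0,\rho),\qquad\Phi(0)=x_0,\qquad
 \dd\Phi_0(t)=X_t(x_0).\]

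The map $f:=\pr\circ\Phi$ has derivative $b(x_0)I$ at the origin. By the Cauchy
estimates, the second derivatives of $f$ and the first derivatives of the bounded
function $b\circ\Phi$ are $O(1/\tau)$ on $\{|t|<\tau/2\}$. Hence there is a uniform
$c_1>0$ such that
\[ \norm{\dd f_t-b(x_0)I}\le\tfrac12|b(x_0)|,\qquad b(\Phi(t))\ne0
 \qquad(|t|<c_1\tau).\]
So $f$ maps $\{|t|<c_1\tau\}$ biholomorphically onto an open set containing the ball
$V'$ of radius $|b(x_0)|c_1\tau/2$ around $\pr(x_0)$. This radius is at least
$c/\sqrt d$ for a uniform $c>0$.

The set $\Sigma:=\Phi(f^{-1}(V'))$ is a holomorphic graph over $V'$ contained in
$Y\cap B_3$. At each of its points $b\ne0$, so $\{G=0\}$ is locally a graph over $z'$
and coincides locally with $\Sigma$. Since $\Sigma\subset Z\cap B_5\subset\{G=0\}$, the
set $\Sigma$ is open in $Z$. Restricting it to a ball of radius $c/\sqrt d$, we obtain
the required sheet.
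\end{proof}

\section{Study of divisors: the upper bound in Theorem \ref{thm: Euclidean} (ii)}

In this section $W=\CC^N$, $\Gamma=\ZZ^{2N}$ and $n=N-1$. We fix $d$, and constants may
now depend on $N$ and $d$. Set
\[ t:=\frac d{\vol(B_1)}=\frac{N!\,d}{\pi^N},\qquad
 \theta:=\Bigl(\frac tN\Bigr)^N=\Bigl(\frac{(N-1)!\,d}{\pi^N}\Bigr)^N.\]

\begin{proposition}\label{prop: upper}
$\dim(\cycles_d:\ZZ^{2N})\le2\theta$.
\end{proposition}

We represent a divisor by a bounded holomorphic section for a metric with slowly
varying curvature. Then we count the metrics and the sections separately. The use of
\eqref{eq: LW} for sharp upper bounds is due to Tsukamoto
\cite{Tsukamoto-YM, Tsukamoto-Brody}.

\subsection{Smoothing the metric}
Fix a radial Schwartz function $\kappa_1\ge0$ of integral one whose Fourier transform
is supported in $\overline B_1$. For $R\ge1$, let $\kappa$ be the convolution of
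$R^{-2N}\kappa_1(\cdot/R)$ and $1_{B_1}/\vol(B_1)$.

A divisor $Z\in\cycles_d$ satisfies $\vol(Z\cap B_r)=O(r^{2N})$ as $r\to\infty$. By the
theorem of Lelong and Stoll \cite[Chapter 3]{LG}, such a divisor is the divisor of an
entire function $F$ of order at most two. Set
\[ \psi:=\kappa*\log|F|,\qquad h_Z:=|F|e^{-\psi}.\]
The function $\psi$ is smooth and plurisubharmonic, and $h_Z\le1$ by the mean value
inequality. Two entire functions of finite order with the same divisor differ by a
factor $e^P$ with $P$ a polynomial, and $\kappa*\mathrm{Re}\,P=\mathrm{Re}\,P$. So all
defining functions of finite order give the same $h_Z$. The map $Z\mapsto h_Z$ commutes
with translations. It is injective, since the orders of vanishing of $h_Z$ give the
multiplicities.

\begin{lemma}\label{lemma: weight}
(i) $0\le\Delta\psi\le2\pi t$ and $|\nabla^3\psi|\le C/R$.

\noindent
(ii) We can choose $F$ so that $\psi(0)=0$ and $|\psi(z)|\le C(1+|z|)^3$. We call such
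$F$ and $\psi$ \emph{normalized}.

\noindent
(iii) If $Z_\nu\to Z$ in $\cycles_d$, then $h_{Z_\nu}\to h_Z$ locally uniformly.
\end{lemma}

\begin{proof}
(i) The measure $\Delta\log|F|$ is $2\pi$ times the volume measure of $Z$. Its
convolution with $1_{B_1}/\vol(B_1)$ takes values in $[0,2\pi t]$. This gives the first
claim. It also shows that, for $\tilde\psi(z):=R^{-2}\psi(Rz)$, each derivative of
$\Delta\tilde\psi$ is bounded independently of $R$ and $Z$.

Fix $x$. Let $E$ be the Newton kernel of $\RR^{2N}$, and set
$\chi_r(z):=\chi((z-x)/r)$ for $r\ge1$. On $B(x,r)$, the function $\tilde\psi$ is the
sum of $E*(\chi_r\Delta\tilde\psi)$ and a harmonic function. The first summand is
$O(r^2)$ on this ball. Its third derivatives at $x$ are uniformly bounded, since
$\nabla^3E$ is integrable at infinity and, near the pole of $E$, we can move the
derivatives to $\chi_r\Delta\tilde\psi$. The subharmonic function $\tilde\psi$ is
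bounded above by a multiple of $(1+|z|)^{5/2}$. So the mean of $|\tilde\psi|$ over
$B(x,r)$ is $o(r^3)$. Hence the third derivatives of the harmonic summand at $x$ tend
to zero as $r\to\infty$. Thus $|\nabla^3\tilde\psi|\le C$, which is the second claim.

(ii) The second order Taylor polynomial of $\psi$ at the origin is the sum of
$\mathrm{Re}\,P$, with $P$ a holomorphic polynomial, and a non-negative Hermitian form
of bounded trace. Replace $F$ by $Fe^{-P}$ and use (i).

(iii) Take normalized $F_\nu$. Then $\log|F_\nu|\le C(1+|z|)^3$, so every subsequence
has a further subsequence converging locally uniformly to an entire function $F$ of
finite order. Since $\int\kappa\log|F_\nu|=0$, we have $F\not\equiv0$. Thus
$\log|F_\nu|\to\log|F|$ in $L^1_{\mathrm{loc}}$, and $Z$ is the divisor of $F$. The
mean value inequality at a point where $F\ne0$ shows that
$\int_{B_r}\bigl|\log|F_\nu|\bigr|$ is bounded by a multiple of $r^{2N+3}$ for $r\ge1$,
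uniformly along the subsequence. Hence $\kappa*\log|F_\nu|\to\kappa*\log|F|$ locally
uniformly, and the claim follows.
\end{proof}

Set $\Lambda_L:=[0,L]^{2N}$ and $\Lambda_L^+:=[-L,2L]^{2N}$.

\begin{lemma}\label{lemma: counting weights}
For each $R$ there is $C_R>1$ with the following property. For $0<\varepsilon<1$ and
all sufficiently large $L$, the normalized functions $\psi$ can be divided into at most
$(C_R/\varepsilon)^{(6L/R)^{2N}}$ classes of diameter at most $\varepsilon$ in the
supremum norm on $\Lambda^+_L$.
\end{lemma}

\begin{proof}
Take a Schwartz function $S$ whose Fourier transform equals one near $\overline B_1$
and is supported in $(-\pi,\pi)^{2N}$. The function $\psi$ has polynomial growth, and
its Fourier transform is supported in $\overline B_{1/R}$. So the sampling formula
holds:
\[ \psi(z)=\sum_{j\in\ZZ^{2N}}\psi(Rj)\,S(z/R-j).\]
By Lemma \ref{lemma: weight} (ii), the terms with $Rj\notin[-2L,3L]^{2N}$ contribute
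$o(1)$ as $L\to\infty$, uniformly in $\psi$ and in $z\in\Lambda_L^+$. Hence, for a
suitable constant $C$, it is enough to classify $\psi$ by the integers
$\lfloor C\psi(Rj)/\varepsilon\rfloor$ with $Rj\in[-2L,3L]^{2N}$.

There are at most $(5L/R+1)^{2N}$ of these integers. Read them along the lines parallel
to the first real axis. The third differences of $\psi(Rj)$ are $O(R^2)$. So each
integer has at most $C_R/\varepsilon$ possible values once the preceding three are
known. The first three integers on each of the $O(L^{2N-1})$ lines have
$O(L^3/\varepsilon)$ possible values. They contribute a factor $\exp(o(L^{2N}))$.
\end{proof}

\subsection{Counting bounded sections}

\begin{lemma}\label{lemma: counting sections}
For every $\theta'>\theta$ there are $R_0$ and $C'$ with the following property. Let
$R\ge R_0$ and $0<\varepsilon<1$, and let $L$ be sufficiently large in terms of
$\theta'$ and $\varepsilon$. For every normalized $\psi$, the set of entire functions
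$G$ with $|G|\le3e^\psi$ on $\Lambda_L^+$ can be divided into at most
$(C'/\varepsilon)^{2\theta'L^{2N}}$ classes of diameter at most $\varepsilon$ in the
norm $\sup_{\Lambda_L}|G|e^{-\psi}$.
\end{lemma}

\begin{proof}
We combine a local bound on the Bergman kernel, as in Berman \cite{Berman}, with a
trace argument, as in Landau \cite{Landau}. Fix $\theta''\in(\theta,\theta')$ and
$\eta\in(0,1)$ with $(\theta+\eta)/(1-\eta)<\theta''$. In this proof constants may also
depend on these choices. Write $\norm G_A^2:=\int_A|G|^2e^{-2\psi}$.

\emph{Step 1.} There are $T$ and $R_0$ such that, for $R\ge R_0$, all $x$ and all
holomorphic functions $G$ on $B(x,T)$,
\begin{equation}\label{eq: Bergman}
 |G(x)|^2e^{-2\psi(x)}\le(\theta+\eta)\norm G^2_{B(x,T)}.
\end{equation}
Indeed, by Lemma \ref{lemma: weight} (i), in suitable unitary coordinates $w$ centered
at $x$ we have
\[ \psi=\mathrm{Re}\,P+\frac\pi2\sum_{l=1}^Nt_l|w_l|^2+O(T^3/R)\quad\text{on }B(x,T),\]
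where $P$ is holomorphic, $t_l\ge0$ and $\sum t_l\le t$. Apply the mean value inequality
to $|Ge^{-P}|^2$ on the polydisc of radius $s:=T/\sqrt N$, with the weight
$\exp(-\pi\sum t_l|w_l|^2)$. From $y/(1-e^{-y})\le1+y$ $(y>0)$ we get
\[ \prod_l\Bigl(\int_{|w_l|<s}e^{-\pi t_l|w_l|^2}\Bigr)^{-1}
 \le\prod_l\Bigl(t_l+\frac1{\pi s^2}\Bigr)\le\Bigl(\frac tN+\frac1{\pi s^2}\Bigr)^N.\]
So \eqref{eq: Bergman} holds if we take first $T$ and then $R_0$ large.

\emph{Step 2.} Let $A'$ be a bounded open set containing the $T$-neighborhood of a
measurable set $A$. Consider the Hilbert space of holomorphic functions on $A'$ with
the norm $\norm\cdot_{A'}$. The Hermitian form $\norm G_A^2$ on it has eigenvalues in
$[0,1]$. Its trace is the integral over $A$ of
$\sup_{\norm G_{A'}=1}|G(x)|^2e^{-2\psi(x)}$, which is at most $(\theta+\eta)\vol(A)$
by \eqref{eq: Bergman}. Let $\Pi$ be the orthogonal projection to the eigenspaces with
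eigenvalues greater than $\lambda>0$. Then
\begin{equation}\label{eq: projection}
 \mathrm{rank}\,\Pi\le\frac{(\theta+\eta)\vol(A)}\lambda,\qquad
 \norm G_A^2\le\norm{\Pi G}_{A'}^2+\lambda\norm G_{A'}^2.
\end{equation}

\emph{Step 3.} Tile $\CC^N$ by the cubes $Q$ of a grid of side $\ell>2T$. Let $Q^-$ and
$3Q$ be the concentric cubes of sides $\ell-2T$ and $3\ell$. Apply
\eqref{eq: projection} to the two triples
\[ (A,A',\lambda)=(Q^-,\,Q,\,1-\eta),\qquad
 \Bigl(Q\setminus Q^-,\,3Q,\,\frac\eta{4\cdot9^N}\Bigr).\]
Let $\Pi_QG$ be the pair of the two projections of $G$. It lies in a complex Hilbert
space of dimension at most
\[ \frac{\theta+\eta}{1-\eta}\,\ell^{2N}+O(\ell^{2N-1})\le\theta''\ell^{2N},\]
where we fix $\ell$ so large that the last inequality holds. Adding the two
inequalities given by \eqref{eq: projection}, we get
$\eta\norm G_Q^2\le|\Pi_QG|^2+\frac\eta{4\cdot9^N}\norm G_{3Q}^2$. Since $3Q$ consists
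of $9^N$ tiles $Q'$,
\[ \norm G_Q\le\eta^{-1/2}|\Pi_QG|+\tfrac12\max_{Q'\subset3Q}\norm G_{Q'}.\]
Iterate this $\lfloor\sqrt L/\ell\rfloor$ times and use \eqref{eq: Bergman}. For large
$L$ and every entire function $G$,
\begin{equation}\label{eq: sampling inequality}
 \sup_{\Lambda_L}|G|e^{-\psi}\le C_3\max_Q|\Pi_QG|
 +C_3\,2^{-\sqrt L/\ell}\sup_{\Lambda_L^+}|G|e^{-\psi}.
\end{equation}
Here $Q$ runs over the tiles in $[-2\sqrt L,L+2\sqrt L]^{2N}$. Their number is
$(1+o(1))(L/\ell)^{2N}$.

If $|G|\le3e^\psi$ on $\Lambda_L^+$, then each $\Pi_QG$ lies in a ball of bounded
radius. Divide this ball into at most $(C'/\varepsilon)^{2\theta''\ell^{2N}}$ pieces of
diameter at most $\varepsilon/(2C_3)$, and classify $G$ by the pieces containing the
vectors $\Pi_QG$. The lemma follows by applying \eqref{eq: sampling inequality} to the
difference of two functions in one class.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: upper}]
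Fix $\theta'>\theta$ and $R\ge R_0$. By Lemma \ref{lemma: weight} (iii) and the
compactness of $\cycles_d$,
\[ \dist(Z,Z'):=\sup_{z\in\CC^N}2^{-|z|}\,|h_Z(z)-h_{Z'}(z)|\]
is a distance compatible with the topology. Choose a normalized $F$ for each $Z$.
Divide $\cycles_d$ by Lemma \ref{lemma: counting weights}, and choose one weight
$\psi_0$ from each class. For the members of this class,
\[ |F|\le3e^{\psi_0},\qquad\bigl|h_Z-|F|e^{-\psi_0}\bigr|\le2\varepsilon
 \qquad\text{on }\Lambda_L^+.\]
Subdivide the class by Lemma \ref{lemma: counting sections} applied to $\psi_0$. For
large $L$ we obtain at most
\[ (C_R/\varepsilon)^{(6L/R)^{2N}}(C'/\varepsilon)^{2\theta'L^{2N}}\]
classes, in each of which $\sup_{\Lambda_L}|h_Z-h_{Z'}|\le5\varepsilon$. Since
$0\le h_Z\le1$, the points with $|z|>\log_2(1/\varepsilon)$ contribute at most
$\varepsilon$ to $\dist$. By translation invariance, the above number therefore bounds
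$\#(\cycles_d,\dist_{\Omega_{L'}},5\varepsilon)$ with
$L'=L-O(1+|\log\varepsilon|)$. Now \eqref{eq: LW} gives
\[ \dim(\cycles_d:\ZZ^{2N})\le(6/R)^{2N}+2\theta'.\]
Let $R\to\infty$, and then let $\theta'\to\theta$.
\end{proof}

\section{Infinite gluing: the lower bounds in Theorem \ref{thm: Euclidean}}

Let $W=\CC^N$, $\Gamma=\ZZ^{2N}$ and $m:=n+1$.

\begin{proposition}\label{prop: lower}
For both $X_d=\sets_d$ and $X_d=\cycles_d$,
\[ \liminf_{d\to\infty}\frac{\dim(X_d:\ZZ^{2N})}{d^m}
 \ge2\left(\frac{(m-1)!}{4^{N-m}\pi^m}\right)^m.\]
\end{proposition}

\begin{proof}
As in \cite[Section 6]{MT}, we add up infinitely many rational functions with cubic
decay. Triple poles would lose the constant. So each function gets only one pole of its
own, and shares the other two with many neighbors.

Let $k$ be a positive integer, and set $\Lambda:=k^{-1}\ZZ[i]$. For $\lambda\in\Lambda$,
let $[\lambda]\in\ZZ[i]$ be the point with $\lambda-[\lambda]\in[0,1)^2$, and set
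\[ r_\lambda(\zeta):=\frac1{(\zeta-\lambda)\bigl((\zeta-[\lambda])^2-(4k)^{-2}\bigr)}.\]
Its poles are simple and belong to $P:=\Lambda\cup(\ZZ[i]\pm1/(4k))$. Let $\sigma$ be an
entire function whose zeros are simple and are exactly the points of $P$. For a family
$c=(c_\lambda)_{\lambda\in\Lambda^m}$ of complex numbers with
$|c_\lambda|\le\varepsilon$, define on $\CC^m$
\[ f_c(z):=1+\sum_{\lambda\in\Lambda^m}c_\lambda\,
 r_{\lambda_1}(z_1)\cdots r_{\lambda_m}(z_m),\qquad
 F_c(z):=\sigma(z_1)\cdots\sigma(z_m)f_c(z).\]
The series $\sum_\lambda|\sigma r_\lambda|$ converges locally uniformly. So $F_c$ is
entire, and it depends continuously on $c$ in the product topology.

Let $\mathcal G\subset\CC$ be the set of points whose real or imaginary part belongs to
$k^{-1}(\ZZ+1/2)$. It has positive distance from $P$, so the periodic function
$\sum_\lambda|r_\lambda|$ is bounded on it. Hence, for small $\varepsilon$,
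\begin{equation}\label{eq: on the grid}
 |f_c-1|\le1/2\quad\text{on }\mathcal G^m.
\end{equation}
In particular $F_c\not\equiv0$. Let $D_c$ be its divisor. The map $c\mapsto D_c$ is
continuous. It is $\ZZ[i]^m$-equivariant, because $D_c=D_0+\mathrm{div}(f_c)$.

\emph{The map is injective.} Suppose $D_c=D_{c'}$. Then $g:=f_c/f_{c'}$ is entire, and
$|g|\le3$ on $\mathcal G^m$ by \eqref{eq: on the grid}. The maximum principle on
products of squares shows that $g$ is bounded, and hence constant. Multiply
$f_c=gf_{c'}$ by $\prod_l(z_l-\lambda_l)$ and evaluate at $\lambda\in\Lambda^m$. We get
$c=gc'$. Then $0=f_c-gf_{c'}=1-g$, and so $c=c'$.

\emph{Volume and multiplicities.} The divisor $D_0$ is the reduced sum of the
hyperplanes $\{z_l=p\}$, $p\in P$. Let $v_k$ be the supremum of its volume in unit
balls. By Riemann sums,
\[ v_k=(1+o(1))\,mk^2\,\frac{\pi^m}{m!}\qquad(k\to\infty).\]
We claim that, for fixed $k$ and sufficiently small $\varepsilon$, every $D_c$ is
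reduced and has volume at most $v_k+1$ in every unit ball. If not, take counterexamples
$c^\nu$ with $\sup_\lambda|c^\nu_\lambda|\to0$. By equivariance we can assume that the
center of the offending ball, or a point of a multiple component $Y_\nu$, lies in the
unit cube. We have $D_{c^\nu}\to D_0$, and spheres have zero volume for $D_0$. This
excludes the offending balls for large $\nu$. In the other case a subsequence of
$Y_\nu$ converges to a non-zero cycle $Y$ with $2Y\le D_0$. This is impossible since
$D_0$ is reduced.

Finally, choose a family $c(b)$ independently for each $b\in\ZZ[i]^{N-m}$, and form the
reduced $n$-cycle
\[ \sum_bD_{c(b)}\times\{b\}\quad\text{in }\CC^m\times\CC^{N-m}.\]
An open unit ball meets at most $4^{N-m}$ of the subspaces $\CC^m\times\{b\}$. So this
cycle belongs to $\cycles_d$ whenever $d\ge4^{N-m}(v_k+1)$. Being reduced, it is
determined by its support. There are $k^{2m}$ complex parameters for each unit cube.
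Thus we have embedded the shift $([0,1]^{2k^{2m}})^{\ZZ^{2N}}$ equivariantly in
$\cycles_d$ and in $\sets_d$, and
\[ \dim(X_d:\ZZ^{2N})\ge2k^{2m}\qquad\text{if }d\ge4^{N-m}(v_k+1).\]
Take the largest such $k$ and let $d\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Euclidean}]
Part (i) follows from Theorem \ref{thm: main} and Proposition \ref{prop: lower}. For
$m=N$ the constants in Propositions \ref{prop: upper} and \ref{prop: lower} coincide,
which gives (ii).
\end{proof}

\end{document}
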